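# Bad reduction and the Mumford–Tate conjecture for arbitrary endomorphism algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Mumford–Tate conjecture for every geometrically simple abelian variety over a number field that does not have potentially good reduction everywhere, apart from two explicit numerical families. There is no restriction on the endomorphism algebra and no coprimality condition on the toric rank. The main step is to show that, for infinitely many $\ell$, the monodromy operator at one bad place generates the derived $\ell$-adic Lie algebra as an ideal. We prove this by a transcendence argument on a totally $v$-adic part of the isogeny class.

## 1. Introduction

Let $A$ be a geometrically simple abelian variety of dimension $g$ over a number field $K\subset\mathbb C$. Let $G$ be its Mumford–Tate group, and let $H_\ell$ be the identity component of the Zariski closure of the Galois image in $\mathrm{GL}(V_\ell A)$. The Mumford–Tate conjecture (MT) says that $H_\ell=G_{\mathbb Q_\ell}$ for all $\ell$.

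Call a finite place $v$ *bad* if $A$ does not have potentially good reduction at $v$. Let $t>0$ be the toric rank of the semistable reduction above $v$. Let $D=\mathrm{End}^0(A_{\bar K})$ have centre $E$, write $[D:E]=e^2$, and put
$$n=\frac{2g}{e[E:\mathbb Q]},\qquad r=\frac{t}{e[E:\mathbb Q]}.$$
For $\sigma:E\to\mathbb C$, let $e\,n_\sigma^+$ be the dimension of the $\sigma$-eigenspace of $\mathrm{Lie}\,A_{\mathbb C}$, and put $n_\sigma^-=n-n_\sigma^+$. In Albert types I–III we have $n_\sigma^\pm=n/2$.

### Previous results

The following cases of MT are known under hypotheses of bad reduction.

- Lesin's main theorem [Le] treats $D$ imaginary quadratic with $\gcd(r,g)=1$, provided $(g,r)$ is neither $(56,15)$ nor of the form $(m(m+1)/2,\,m-1)$. He also treats $D=\mathbb Q$ with $t=2$ or $\gcd(t,2g)=1$.
- Noot [No] settles $D=\mathbb Q$, $g=4$.
- Hall [Ha] proves an open image theorem for $D=\mathbb Q$, $t=1$. Hindry and Ratazzi [HR] prove MT in types I and II when $r=1$.

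Without reduction hypotheses, Pink [Pi] proves MT when $D=\mathbb Q$ and $2g$ is neither a $j$-th power nor $\binom{2j}{j}$ for an odd $j>1$. Types I and II are known when $n/2$ is odd or equal to $2$, and when $E=\mathbb Q$ and $n$ satisfies Pink's condition; see [HR], and [CF] for type III. Vasiu [Va] proves MT when the adjoint Shimura datum has type $B$, $D^{\mathbb R}$, $C_h$ with $h$ odd, or certain types $A$ and $D^{\mathbb H}$. Commelin [Co] proves that MT is stable under products.

### Results

Call $(A,v)$ *exceptional* if one of the following holds, with parameters as in the table.

- **Exterior type:** $n=\binom mj$, $r=\binom{m-2}{j-1}$, and $\{n_\sigma^+,n_\sigma^-\}=\{\binom{m-1}{j-1},\binom{m-1}{j}\}$ for every $\sigma$.
- **Spin type:** $n=2^s$ with $s\ge4$, $r\in\{n/4,n/2\}$, and $n_\sigma^+=n_\sigma^-$ for every $\sigma$.

| Albert type | exterior | spin |
|---|---|---|
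| I, II | $m=2j$, $j\ge3$ odd | $s\equiv1,2 \pmod 4$ |
| III | $m=2j$, $j\ge4$ even | $s\equiv0,3\pmod 4$ |
| IV | $2\le j<m/2$ | $s$ even |

**Theorem A.** *If $A$ has a bad place $v$ such that $(A,v)$ is not exceptional, then MT holds for $A$. Moreover, unless $A$ has type III with $n=8$, the group $G^{\mathrm{der}}$ is the derived group of the connected centralizer of $D$ in $\mathrm{Sp}_{2g}$.*

**Corollary.** *Suppose $A$ has a bad place. Then MT holds in each of the following cases.*

1. *$r\le2$.*
2. *The reduction is purely toric and $n$ is not one of $16,32,64,\dots$*
3. *$g$ is divisible neither by $16$ nor by any $\binom mj$ with $2\le j<m/2$. This includes all $g\le9$.*

Indeed, exceptional pairs have $r\ge3$, and those of exterior type have $r<n/2$. For (3), note that $n/2$ always divides $g$, that $n$ divides $g$ in types III and IV, and that $\frac12\binom{2j}j=\binom{2j-1}{j-1}$.

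For $D$ imaginary quadratic, Theorem A removes Lesin's coprimality hypothesis. The exceptional pairs with $\gcd(r,g)=1$ are among those he excludes, and each is now excluded for only one unordered signature. A simple case outside all the results listed above is that of $D=E$ totally real of degree at least $2$, with $g=4[E:\mathbb Q]$ and purely toric reduction at one place.

We do not prove MT in the exceptional cases. Their invariants are those of the exterior-power and spin embeddings of Shimura varieties into Siegel space [De, 1.3].

The main new ingredient has no exceptions. Let $\mathfrak h_\ell=\mathrm{Lie}\,H_\ell^{\mathrm{der}}$, and let $N_\ell\in\mathfrak h_\ell$ be the monodromy operator at $v$.

**Theorem B.** *If $v$ is bad, then for infinitely many $\ell$ the element $N_\ell$ generates $\mathfrak h_\ell$ as an ideal.*

Since $N_\ell^2=0$, the operator $N_\ell$ acts on only one tensor factor of each irreducible constituent of $V_\ell A$. Lesin excludes other tensor factors by his coprimality hypothesis. For $D=\mathbb Q$ one could instead use Pink's $\mathbb Q$-simplicity theorem [Pi, Theorem 5.13], but that statement fails for general $E$. Theorem B excludes the other factors in all cases.

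To prove it, we observe that an ideal missed by $N_\ell$ gives a Galois-stable set of isogenous abelian varieties, all defined over $K_v$. With suitable bases of their Lie algebras, they lie on a $v$-adic analytic hypersurface and have small height. A polynomial of low degree therefore vanishes at very many of them, which contradicts a zero estimate. The auxiliary polynomial is in the tradition of Schneider's method and of [BP] and [BDGP]. The zero estimate uses the idea of Edixhoven and Yafaev [EY] of intersecting a variety with its Hecke translates.

## 2. Preliminaries

Fix a bad place $v$, of residue characteristic $p$. Write $\Lambda=H_1(A(\mathbb C),\mathbb Z)$, $V=\Lambda\otimes\mathbb Q$, $T_\ell=\Lambda\otimes\mathbb Z_\ell$ and $V_\ell=V\otimes\mathbb Q_\ell$. Put $G'=G^{\mathrm{der}}$ and $\mathfrak g=\mathrm{Lie}\,G'$. Let $\rho=(\rho_\ell)$ be the adelic representation of $\Gamma_K=\mathrm{Gal}(\bar K/K)$.

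After an isogeny and a finite extension of $K$, we may assume the following.

- $A$ is principally polarized and semistable, and its toric part at $v$ is split.
- All endomorphisms and $12$-torsion points are defined over $K$, and $K$ contains all conjugates of $E$.
- $\rho_\ell(\Gamma_K)\subset H_\ell(\mathbb Q_\ell)$ for all $\ell$, and $\rho(\Gamma_K)=\prod_\ell\rho_\ell(\Gamma_K)$ (Serre; see [Se2] and [Zy, §2]).

Fix an embedding $\bar K\subset\bar K_v$, with decomposition group $\Gamma_v$. The letters $c,C$ denote positive constants that depend only on these data and on fixed choices. Their values may change from line to line.

We use the following results. A convenient source for (F1)–(F3) is [Zy, §2].

**(F1)** $H_\ell$ is a reductive subgroup of $G_{\mathbb Q_\ell}$ with commutant $D\otimes\mathbb Q_\ell$ (Deligne, Faltings). The two groups have the same connected centre [Va, Theorem 1.3.1]. If they are equal for one $\ell$, they are equal for all $\ell$ [LP, Theorem 4.3].

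**(F2)** (Serre.) There is a place $\mathfrak q$ of good reduction and odd residue characteristic such that, whenever $\mathfrak q\nmid\ell$, the element $\rho_\ell(\mathrm{Frob}_{\mathfrak q})$ generates a Zariski-dense subgroup of a maximal torus of $H_\ell$.

**(F3)** (Masser–Wüstholz [MW].) If $K'/K$ is finite and $\ell\ge C[K':K]^C$, then $A[\ell]$ is a semisimple $\Gamma_{K'}$-module with commutant $\mathrm{End}(A)/\ell$.

**(F4)** (Grothendieck [Gr].) Let $S$ be the toric part of the reduction at $v$, and let $\ell\ne p$. Then $N_\ell^2=0$, and the image $V_\ell^t$ of $N_\ell$ satisfies $V_\ell^t\cap T_\ell=X_*(S)\otimes\mathbb Z_\ell(1)$.

**(F5)** If $G^{\mathrm{ad}}$ is anisotropic over $\mathbb Q$, then $A$ has no bad place. This is Morita's conjecture, proved by Lee following work of Paugam and Vasiu; see [MP, Theorem 5].

Over $\mathbb C$ or $\bar{\mathbb Q}_\ell$, the $\sigma$-eigenspace of $E$ in $V$ is $W_\sigma^{\oplus e}$, where $\dim W_\sigma=n$. By (F1), the $W_\sigma$ are irreducible and pairwise non-isomorphic, both for $G$ and for $H_\ell$. Since $X_*(S)_{\mathbb Q}$ is an $E$-vector space, $N_\ell$ has rank $r>0$ on every $W_\sigma$.

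**Lemma 2.1.** *The group $G^{\mathrm{ad}}$ is $\mathbb Q$-simple and has no compact real factor. Exactly one simple factor of $\mathfrak g_{\mathbb C}$ acts nontrivially on each $W_\sigma$, and $n_\sigma^\pm>0$.*

*Proof.* By (F5), $G^{\mathrm{ad}}$ has an isotropic $\mathbb Q$-simple factor $G_1$. All real factors of $G_1$ are noncompact, so the Hodge cocharacter $\mu$ is nontrivial on every simple factor of $G_{1,\mathbb C}$. The algebra $\mathrm{Lie}\,G_1$ acts nontrivially on one $W_\sigma$, hence on all of them by conjugation.

Since $\mu$ has at most two weights on $W_\sigma$, it is nontrivial on at most one of the simple factors acting there. This factor belongs to $G_1$. Hence $\mu$ is trivial on every other $\mathbb Q$-simple factor of $G^{\mathrm{ad}}$, and by the minimality of $G$ there are no others. All the assertions follow. ∎

For $\ell\neq p$, let $\mathfrak k_\ell$ be the sum of the simple ideals of $\mathfrak h_\ell$ in which $N_\ell$ has zero component. Theorem B says that $\mathfrak k_\ell=0$ for infinitely many $\ell$.

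**Lemma 2.2.** *The ideal $\mathfrak k_\ell$ preserves $V_\ell^t$ and commutes with $\rho_\ell(\Gamma_v)$.*

*Proof.* It commutes with $N_\ell$, so it preserves $V_\ell^t$. The kernel of its action on $V_\ell^t$ is an ideal of $\mathfrak h_\ell$ that kills a nonzero vector in each irreducible $W_\sigma$. This kernel is therefore zero. Now $\Gamma_v$ normalizes $\mathfrak k_\ell$ and acts on $V_\ell^t$ by scalars, so it centralizes $\mathfrak k_\ell$. ∎

Theorem B is clear for $g=1$, so we assume $g\ge2$ in §§3–5.

## 3. Framed abelian varieties

Let $\mathcal P$ be the moduli space over $\mathbb Q$ of principally polarized abelian varieties of dimension $g$ together with a *frame*, that is, a basis of the Lie algebra. Automorphisms act faithfully on the Lie algebra, so $\mathcal P$ is a smooth quasi-projective variety.

A *form of degree $\le k$* is a regular function on $\mathcal P$ that is polynomial of degree $\le k$ in the frame. These are sums of vector-valued Siegel modular forms. By Koecher's principle they extend over toroidal compactifications, for which we refer to [FC].

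The Hodge line bundle is ample on the minimal compactification. Hence the sets $\{\psi\ne0\}$, for scalar cusp forms $\psi$, are affine and cover $\mathcal P$. Every regular function on $\{\psi\neq0\}$ is a cusp form divided by a power of $\psi$. We may therefore fix cusp forms $x_1,\dots,x_R$ over $\mathbb Q$ that embed $\mathcal P$ as a locally closed subvariety of $\mathbb A^R$.

The *degree* of a closed subset of a power of $\mathcal P$ is the sum of the degrees of the closures of its geometric irreducible components. We use Bézout's inequality $\deg(X\cap Y)\le\deg X\deg Y$, and the fact that linear projections do not increase degrees.

For $a\ge2$, let $\mathcal T_a\subset\mathcal P\times\mathcal P$ consist of the pairs related by a quasi-isogeny $\phi$ that preserves polarizations and frames and for which $a\phi$ is an isogeny. Such a $\phi$ is determined by its derivative. So $\mathcal T_a$ is a closed subvariety, finite étale over each factor of degree $\delta\le a^C$.

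**Lemma 3.1.** $\deg\mathcal T_a\le a^C$.

*Proof.* On a fixed normal projective model of $\mathcal P$, Koecher's principle bounds the polar divisor of a form of degree $\le k$ by $k$ times a fixed divisor. Such a form is thus a quotient of polynomials of degree $\le Ck$ in the $x_i$.

The characteristic polynomial of $x_i\circ\mathrm{pr}_2$ for the covering $\mathrm{pr}_1:\mathcal T_a\to\mathcal P$ is monic of degree $\delta$. Its coefficients are forms of degree $\le C\delta$. Clearing denominators gives $R$ equations of degree $\le a^C$ on $\mathcal P\times\mathbb A^R$. Their zero set contains $\mathcal T_a$ and is finite over a dense open subset of $\mathcal P$. Each component of $\mathcal T_a$ is therefore a component of this zero set, and Bézout's inequality applies. ∎

Let $\mathcal D$ be the complex manifold of pairs $(J,f)$, where $J$ is a complex structure in the Siegel space of $V_{\mathbb R}$ and $f$ is a basis of $(V_{\mathbb R},J)$. The group $\mathrm{Sp}(V_{\mathbb R})$ acts on $\mathcal D$. Each self-dual lattice $L\subset V$ gives a Galois covering
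$$\pi_L:\mathcal D\to\mathcal P(\mathbb C),\qquad (J,f)\mapsto(V_{\mathbb R}/L,J,f),$$
with group $\mathrm{Sp}(L)$. We have $\pi_{\gamma L}=\pi_L\circ\gamma^{-1}$ for $\gamma\in\mathrm{Sp}(V)$.

Choose a frame $f_0$ of $A$ over $K$ consisting of eigenvectors for $E$. Let $u_0=(J_0,f_0)\in\mathcal D$ be the corresponding point, and put $z(L)=\pi_L(u_0)$. This is an algebraic point, and
$$\tau z(L)=z(\rho(\tau)L)\qquad(\tau\in\Gamma_K).$$

Let $G^{\mathrm{sc}}$ be the simply connected cover of $G'$, let $\Theta$ be the image of $G^{\mathrm{sc}}(\mathbb Q)$ in $G'(\mathbb Q)$, and put $\mathcal H=\Theta\Lambda$. By strong approximation $\mathcal H=G^{\mathrm{sc}}(\mathbb A_f)\Lambda$. So $\mathcal H$ is stable under $\Gamma_K$.

Let $Z\subset\mathcal P$ be the Zariski closure of $z(\mathcal H)$, and put $d=\dim Z$. It is defined over $K$. Since $\Theta$ is dense in $G'(\mathbb R)^+$, the variety $Z_{\mathbb C}$ is the Zariski closure of $\pi_L(G'(\mathbb R)^+u_0)$ for every $L\in\mathcal H$. In particular it is irreducible.

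**Lemma 3.2.** *There are positive integers $\alpha_1,\dots,\alpha_g$ such that $Z$ is stable under the action of $\mathbb G_m$ in which $\lambda$ multiplies the $i$-th frame vector by $\lambda^{\alpha_i}$. In particular $d\geq1$.*

*Proof.* Let $J'$ be the component of $J_0\in\mathrm{Lie}\,G_{\mathbb R}$ in $\mathfrak g_{\mathbb R}$. On $W_\sigma$ it is the traceless part of $J_0$. It therefore acts on the $\sigma$-eigenspace of $\mathrm{Lie}\,A_{\mathbb C}$ by $2\sqrt{-1}\,n_\sigma^-/n$.

Put $\alpha_i=n_\sigma^-$ if the $i$-th vector of $f_0$ lies in that eigenspace. This is positive by Lemma 2.1. For $|\lambda|=1$ we get $\lambda\cdot u_0\in\exp(\mathbb RJ')u_0$. The action on frames commutes with $G'(\mathbb R)^+$, so the unit circle preserves $G'(\mathbb R)^+u_0$. Now take Zariski closures. ∎

## 4. A zero estimate

**Lemma 4.1.** *There is a constant $C_1$ with the following property. Let $B\geq 2$, and let $Y\subsetneq Z$ be an irreducible closed subvariety over $\bar K$, of degree $\le B$ and with at most $B$ conjugates over $K$. Let $\ell\ge B^{C_1}$ be prime. Suppose that $L_1,L_2\in\mathcal H$ satisfy*
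$$L_1\otimes\mathbb Z_\ell=T_\ell,\qquad L_2\otimes\mathbb Z_\ell=bT_\ell\ne T_\ell,$$
*where $b\in G(\mathbb Q_\ell)$ is unipotent. Then the germs at $u_0$ of $\pi_{L_1}^{-1}Y$ and $\pi_{L_2}^{-1}Y$ have no common irreducible component.*

*Proof.* Suppose $\mathcal Y$ is a common component. Let $\tilde Y$ be the irreducible component of the analytic set $\pi_{L_1}^{-1}Y$ that contains it. Put
$$\mathcal F=\{L\in\mathcal H:\pi_L(\mathcal Y)\subset Y\},\qquad \Delta=\{\gamma\in\mathrm{Sp}(V):\gamma\tilde Y=\tilde Y,\ \gamma\mathcal H=\mathcal H\}.$$
Then $L_1,L_2\in\mathcal F$. By analytic continuation, a lattice $L\in\mathcal H$ lies in $\mathcal F$ exactly when $\tilde Y$ is a component of $\pi_L^{-1}Y$.

*Step 1: $\mathcal F=\Delta L_1$.* The variety $Z$ lies over the special subvariety of $\mathcal A_g$ defined by $G$. So the Mumford–Tate group at every point of $\tilde Y$ has dimension at most $\dim G$. As $u_0\in\tilde Y$, the generic Mumford–Tate group on $\tilde Y$ is $G$. Every element of $\mathrm{Sp}(V)$ stabilizing $\tilde Y$ therefore normalizes $G$, and hence $\Theta$. In particular, the stabilizer $\Pi$ of $\tilde Y$ in $\mathrm{Sp}(L_1)$ lies in $\Delta$.

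Let $L=\theta L_1\in\mathcal F$ with $\theta\in\Theta$. Then $\theta^{-1}\tilde Y$ is a component of $\pi_{L_1}^{-1}Y$, so it equals $\eta\tilde Y$ for some $\eta\in\mathrm{Sp}(L_1)$. The element $\theta\eta$ stabilizes $\tilde Y$, normalizes $\Theta$ and sends $L_1$ to $L$. Thus it lies in $\Delta$. The reverse inclusion is clear.

*Step 2: $\mathcal F$ is finite.* We must show that $[\Delta:\Pi]<\infty$.

Let $\mathcal N$ be the normalizer of $G$ in the algebraic group $\mathrm{Sp}(V)$. The centralizer of $G$ in $\mathrm{Sp}(V_{\mathbb R})$ is compact, since it commutes with $J_0$. So $(\mathcal N/G')(\mathbb R)$ is compact, and the arithmetic group $\mathcal N(\mathbb Q)\cap\mathrm{Sp}(L_1)$ has finite image in it. Since $\Delta\subset\Theta\cdot(\mathcal N(\mathbb Q)\cap\mathrm{Sp}(L_1))$, the subgroup $\Delta^+=\Delta\cap G'(\mathbb R)^+$ has finite index in $\Delta$.

If $J$ is constant on $\tilde Y$, then $\Delta^+$ consists of Hodge endomorphisms. It lies in the finite centre of $G'$, and we are done.

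Suppose $J$ is not constant. The group $\Pi$ is the monodromy group of the universal abelian scheme over the smooth locus of $Y$. It is infinite, since bounded holomorphic functions on an irreducible algebraic variety are constant. By the Deligne–André theorem [An, Theorem 1], the identity component of its Zariski closure is a normal subgroup of $G'$. By Lemma 2.1 this subgroup is $G'$.

We claim that $\Delta$ is discrete. Otherwise the Lie algebra of the real closure of $\Delta^+$ is nonzero. It is normalized by $\Pi\cap\Delta^+$, so it is an ideal of $\mathfrak g_{\mathbb R}$. Then $\tilde Y$ is stable under a nontrivial connected normal subgroup $G_0$ of $G'(\mathbb R)^+$. By Lemma 2.1, $\mathrm{Sp}(L_1)\cap G'(\mathbb R)^+$ is an irreducible lattice, so its product with $G_0$ is dense. Hence $Y\supset\pi_{L_1}(G'(\mathbb R)^+u_0)$, contrary to $Y\ne Z$.

Let $Y'$ be the closure of the image of $Y$ in $\mathcal A_g$. Let $\tilde Y'$ be the component of its preimage in Siegel space that contains the image of $\tilde Y$. This image contains an open subset of $\tilde Y'$, so $\Delta$ stabilizes $\tilde Y'$. Because $Y\to Y'$ is dominant, $\Pi$ has finite index in the stabilizer of $\tilde Y'$ in $\mathrm{Sp}(L_1)$. Algebraic subvarieties of $\mathcal A_g$ have finite volume for the invariant metric, so $\Pi\backslash\tilde Y'$ has finite volume. The discrete group $\Delta$ acts properly, so $\Delta\backslash\tilde Y'$ has positive volume. Thus $[\Delta:\Pi]<\infty$.

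*Step 3: the Galois action.* The germ $\mathcal Y$ defines a branch of $Y$ at $z(L_1)$, that is, a point of the normalization of $Y$ above $z(L_1)$. There are at most $\deg Y\le B$ such points. Let $\Gamma'\subset\Gamma_K$ be the subgroup fixing $L_1$, $Y$ and this branch. It has index $\le B^2$ in the stabilizer of $L_1$. That stabilizer surjects onto $\rho_\ell(\Gamma_K)$, because $L_1\otimes\mathbb Z_\ell=T_\ell$ and $\rho(\Gamma_K)$ is the product of its components. So $U=\rho_\ell(\Gamma')$ has index $\le B^2$ in $\rho_\ell(\Gamma_K)$.

The set $\mathcal F$ is stable under $\Gamma'$. Indeed, $(z(L_1),z(L))$ lies on some étale correspondence $\mathcal T_a$, which identifies the formal neighbourhoods of these two points. The condition $L\in\mathcal F$ says that this identification carries the chosen branch into $Y$, and $\Gamma'$ preserves that condition.

By Step 2, $M=\sum_{L\in\mathcal F}L\otimes\mathbb Z_\ell$ is a lattice in $V_\ell$. It is stable under both $\Delta$ and $U$.

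Take $C_1$ large. Then $\ell$ is prime to the discriminant of $\mathrm{End}(A)$. The commutant of $\mathrm{End}(A)$ in $\mathrm{End}(T_\ell)$ is therefore a maximal order
$$\mathcal O\cong\prod_{\lambda\mid\ell}M_n(O_{E_\lambda})$$
in the commutant $\mathcal C$ of $D$ in $\mathrm{End}(V_\ell)$. Apply (F3) to the fixed field of $\rho_\ell^{-1}(U)$. The double centralizer theorem and Nakayama's lemma give $\mathbb Z_\ell[U]=\mathcal O$.

The order $\mathcal C\cap\mathrm{End}(M)$ thus contains $\mathcal O$, and so equals it. Since $\Delta$ normalizes $G$, it normalizes $\mathcal C$, and therefore $\mathcal O$. By Step 1, $bT_\ell=\gamma T_\ell$ for some $\gamma\in\Delta$. This lattice is $\mathcal O$-stable, so $b^{-1}\mathcal Ob\subset\mathcal O$, with equality by maximality. Hence
$$b\in\prod_{\lambda\mid\ell} E_\lambda^\times\,\mathrm{GL}_n(O_{E_\lambda}).$$
As $b$ is unipotent, its determinant in each factor is $1$, so $b\in\mathcal O^\times$. This contradicts $bT_\ell\ne T_\ell$. ∎

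Let $\mathcal L$ be the set of all sufficiently large primes that split completely in some fixed number field. Suppose that for each $\ell\in\mathcal L$ we are given a unipotent $b_\ell\in G(\mathbb Q_\ell)$ with
$$\ell^{2g}b_\ell^{\pm1}\in\mathrm{End}(T_\ell),\qquad b_\ell T_\ell\ne T_\ell.\tag{1}$$
From now on, $a$ denotes a squarefree product of primes in $\mathcal L$. Put
$$\Lambda_a=\Big(\prod_{\ell\mid a}b_\ell\Big)\Lambda,\qquad z_a=z(\Lambda_a).$$
Unipotent elements lift to $G^{\mathrm{sc}}$, so $\Lambda_a\in\mathcal H$.

**Proposition 4.2.** *There is a constant $C_0$ such that, for $k\ge2$, every polynomial $F\in K[x_1,\dots,x_R]$ of degree $\le k$ that vanishes at all $z_a$ with $a\le k^{C_0}$ vanishes on $Z$.*

*Proof.* Suppose $Y_1=Z\cap\{F=0\}$ is a proper subset of $Z$. Choose an integer constant $C$ such that $B_1=k^C\ge\deg Y_1$. Put $B_{i+1}=B_i^{C_2}$, where the integer constant $C_2>2$ is chosen below.

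Enlarge $C_1$ if necessary. By Chebotarev's theorem, we can choose a set $P_i\subset\mathcal L$ of $B_i+1$ primes in $[B_i^{C_1},B_i^{2C_1}]$. These sets are disjoint. For suitable $C_0$, all products in $P_1\cdots P_d$ are at most $k^{C_0}$.

We construct closed subsets $Y_i\subset Z$, defined over $K$, such that
$$\dim Y_i\le d-i,\qquad\deg Y_i\le B_i,\qquad z_a\in Y_i\ \text{ for all }a\in P_i\cdots P_d.$$
For $i=d+1$ this says that $z_1$ lies in the empty set, which is the desired contradiction.

The set $Y_1$ has these properties. Suppose $Y_i$ is given. For each geometric component $Y$ of $Y_i$ and each pair $\ell\ne\ell'$ in $P_i$, put
$$X=\{(y,y_1,y_2)\in Z\times Y\times Y:\ (y,y_1)\in\mathcal T_{\ell^{2g}},\ (y,y_2)\in\mathcal T_{\ell'^{2g}}\}.$$
Take the components of $X$ of dimension less than $\dim Y$, project them to the first factor, and take closures. Let $Y_{i+1}$ be the union of all the resulting sets. It is defined over $K$ and has dimension $\le d-i-1$. By Lemma 3.1 and Bézout's inequality, its degree is at most $B_i^{C_2}$ for a suitable constant $C_2$.

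Let $a\in P_{i+1}\cdots P_d$. The set $Y_i$ has at most $B_i$ components, so two points $z_{a\ell}$ and $z_{a\ell'}$, with $\ell\ne\ell'$ in $P_i$, lie on the same component $Y$. The map
$$u\mapsto(\pi_{\Lambda_a}u,\ \pi_{\Lambda_{a\ell}}u,\ \pi_{\Lambda_{a\ell'}}u)$$
identifies the germ of $X$ at $(z_a,z_{a\ell},z_{a\ell'})$ with a subgerm of $\pi_{\Lambda_{a\ell}}^{-1}Y\cap\pi_{\Lambda_{a\ell'}}^{-1}Y$ at $u_0$. By Lemma 4.1, with $L_1=\Lambda_{a\ell'}$ and $L_2=\Lambda_{a\ell}$, this germ has dimension less than $\dim Y$. Hence $z_a\in Y_{i+1}$. ∎

## 5. Proof of Theorem B

Suppose that $\mathfrak k_\ell\ne0$ for all large $\ell$. Let $\mathcal L$ be the set of sufficiently large primes that split completely in the splitting field of the Frobenius polynomial at $\mathfrak q$. In particular, we take them larger than $2g$ and $p$.

For $\ell\in\mathcal L$, the group $H_\ell$ is split by (F2). So $\mathfrak k_\ell$ contains a nonzero nilpotent element $\xi_\ell$. Scale it to lie in $\mathrm{End}(T_\ell)$ but not in $\ell\,\mathrm{End}(T_\ell)$, and put $b_\ell=\exp(\xi_\ell/\ell)$. Then (1) holds: if $b_\ell$ were integral, so would be its logarithm, because $\ell>2g$.

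Let $\Sigma\subset Z$ be the set of all $\Gamma_K$-conjugates of all the points $z_a$. Each point of $\Sigma$ has the form $z(L)$ with
$$L=\Big(\prod_{\ell\mid a}b'_\ell\Big)\Lambda,\tag{2}$$
where each $b'_\ell$ is the exponential of a nilpotent element of $\mathfrak k_\ell$. By Lemma 2.2, $\Gamma_v$ fixes $L$. Thus the corresponding variety $A_L$ and the quasi-isogeny $\phi_L:A\dashrightarrow A_L$ are defined over $K_v$, and
$$\Sigma\subset Z(K_v).$$
Let $O$ be the valuation ring of $K_v$, with uniformizer $\varpi$.

**Lemma 5.1.** *The set $\Sigma$ is covered by finitely many sets of the form*
$$\{(\varphi_1(w),\dots,\varphi_R(w)):\ w\in Z'(K_v)\cap(\varpi O)^{R'}\},$$
*where $Z'\subset\mathbb A^{R'}_{K_v}$ is an algebraic set of dimension $\le d-1$ and $\varphi_i\in\varpi^{-C}O[[w]]$.*

*Proof. Step 1: an invariant.* The toric part $S_L$ of the reduction of $A_L$ lifts uniquely to a formal subtorus of its Néron model. Differentiating cocharacters gives a map $X_*(S_L)\to\mathrm{Lie}\,A_L$. A generator of $\bigwedge^tX_*(S_L)$ thus gives a nonzero vector $\omega_L\in\bigwedge^t\mathrm{Lie}\,A_L$, defined up to sign.

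We claim that $\phi_L$ sends $\omega_\Lambda$ to $\pm\omega_L$. By uniqueness of the lifts, it suffices to show that the induced map $X_*(S)_{\mathbb Q}\to X_*(S_L)_{\mathbb Q}$ has determinant $\pm1$. At primes not dividing $a$, including $p$, it is an isomorphism of lattices. At a prime $\ell\mid a$, by (F4), (2) and Lemma 2.2, the two lattices are identified with $T_\ell\cap V_\ell^t$ and $b'_\ell(T_\ell\cap V_\ell^t)$. They have the same covolume because $b'_\ell$ is unipotent. This proves the claim.

Since $\phi_L$ preserves frames, the coordinates of $\omega_L$ with respect to the frame are constant on $\Sigma$ up to sign.

*Step 2: charts.* Choose $\nu\in\{3,4\}$ prime to $p$. Let $\bar{\mathcal M}$ be a smooth projective toroidal compactification over $O$ of the moduli space with level $\nu$ structure, and let $\mathcal G$ be its semi-abelian scheme [FC, Chapters IV and V]. Transport a level structure from $A$ to each $A_L$. Each point of $\Sigma$ then gives a point of $\bar{\mathcal M}(O)$, along which $\mathcal G$ pulls back to the identity component of the Néron model.

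There are finitely many residue discs, so we may treat one at a time. On an affine neighbourhood of its special point, choose étale coordinates $y$ vanishing at that point, and trivialize $\mathrm{Lie}\,\mathcal G$. Framed points of the disc are then pairs
$$(y,f)\in\Omega=(\varpi O)^{g(g+1)/2}\times\mathrm{GL}_g(K_v).$$
The $x_i$ are analytic functions on $\Omega$. The quasi-isogenies $\phi_L$ are prime to $p$, so they induce isomorphisms on the Lie algebras of the Néron models. Hence the points coming from $\Sigma$ lie in a compact subset of $\Omega$.

Pull $Z$ back to the frame bundle over the chosen neighbourhood, and let $Z_1$ be the Zariski closure of its image in $(y,f)$-space. It has dimension $\le d$, and it is $\mathbb G_m$-stable by Lemma 3.2.

By rigidity of tori (SGA 3, Exposé IX, §3), the toric part of the fibre of $\mathcal G$ at the special point lifts uniquely to a formal subtorus over the completed local ring. So the vectors $\omega_L$ are, up to sign, the values of a single section of $\bigwedge^t\mathrm{Lie}\,\mathcal G$ given by integral power series in $y$.

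Take a coordinate of this section, with respect to the frame $f$, that is nonzero on $\Sigma$. Square it and divide by its constant value on $\Sigma$. We obtain an analytic function $\vartheta$ on $\Omega$ such that
$$\vartheta=1\ \text{ on }\Sigma,\qquad\vartheta(y,\lambda\cdot f)=\lambda^{-\alpha}\vartheta(y,f).$$
Here $\alpha$ is twice a sum of $t$ of the $\alpha_i$, so $\alpha>0$.

*Step 3: a slice.* Let $z^*\in\Omega$ lie in the closure of our set of points. Then $\vartheta(z^*)=1$. Choose an entry of $f$ that is nonzero at $z^*$, and let $Q$ be the affine hyperplane through $z^*$ on which this entry is constant. The map $(\lambda,w)\mapsto\lambda\cdot w$ from $\mathbb G_m\times Q$ to $(y,f)$-space is étale. Hence $Z'=Z_1\cap Q$ has dimension $\le d-1$.

Every point of $\Sigma$ near $z^*$ can be written as $\lambda\cdot w$, with $\lambda$ near $1$ and $w\in Z'(K_v)$ near $z^*$. The equation $\vartheta(\lambda\cdot w)=1$ gives $\lambda=\vartheta(w)^{1/\alpha}$, which is analytic in $w$. So the $x_i$ are given at these points by analytic functions of $w$. Translating and rescaling $w$ puts them in the required form. By compactness, finitely many such neighbourhoods suffice. ∎

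**Proposition 5.2.** *For every large $k$ there is a polynomial $F\in\mathbb Z[x_1,\dots,x_R]$ of degree $\le k$ that is nonzero on $Z$ and vanishes at all $z_a$ with $\log 2a\le ck^{1/d}$.*

*Proof.* Renumber so that $x_1,\dots,x_d$ are algebraically independent on $Z$. Consider the polynomials in these $d$ variables of degree $\le k$ with coefficients in $\{0,\dots,2^k-1\}$. There are at least $\exp(ck^{d+1})$ of them.

Let $\kappa\ge k$ be an integer. In each chart of Lemma 5.1, such a polynomial gives a series in $\varpi^{-Ck}O[[w]]$. Modulo $\varpi^\kappa$, its values agree with those of its truncation in degree $\le\kappa'=\kappa+Ck$.

The polynomials of degree $\le\kappa'$ in $\varpi^{-Ck}O[w]$ restrict to a free $O$-module of functions on $Z'(K_v)\cap(\varpi O)^{R'}$. Since $\dim Z'\le d-1$, this module has rank $\le C\kappa^{d-1}$. Elements congruent modulo $\varpi^{\kappa'}$ in the module have values congruent modulo $\varpi^\kappa$. So our polynomials induce at most $\exp(C\kappa^d)$ functions $\Sigma\to K_v/\varpi^\kappa O$.

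Take $\kappa=\lfloor c'k^{1+1/d}\rfloor$ with $c'>0$ small. Two distinct polynomials then induce the same function. Their difference $F$ is nonzero on $Z$, has coefficients of absolute value $\le2^k$, and satisfies
$$\mathrm{ord}_vF(z)\ge\kappa\qquad\text{for all }z\in\Sigma.\tag{3}$$

We now bound the height of $F(z_a)$. A fixed integer multiple of each $x_i$ extends over the compactified moduli stack over $\mathbb Z$. It is therefore integral on semistable abelian varieties whose frame vectors lie in the Lie algebra of the Néron model. By (1), $a^{2g}\phi_{\Lambda_a}$ is an isogeny. Hence $Ca^Cx_i(z_a)$ is an algebraic integer for a suitable integer $C$.

At each complex place, $\phi_{\Lambda_a}$ is an isometry for the Hermitian forms of the polarizations. Cusp forms have bounded Petersson norm, so all complex conjugates of $x_i(z_a)$ are bounded by $C$.

It follows that $\beta=(Ca^C)^kF(z_a)$ is an algebraic integer whose complex conjugates are bounded by $(2a)^{Ck}$. By (3), every conjugate of $\beta$ over $K$ has $v$-adic order $\ge\kappa$. If $\beta\ne0$, then
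$$p^{\kappa[K(z_a):K]}\le|N_{K(z_a)/\mathbb Q}\,\beta|\le(2a)^{Ck[K(z_a):\mathbb Q]}.$$
This gives $\kappa\le Ck\log2a$, which fails when $\log 2a\le ck^{1/d}$ with $c$ small. ∎

For large $k$ we have $\log(2k^{C_0})\le ck^{1/d}$. Propositions 4.2 and 5.2 then contradict each other. This proves Theorem B. ∎

## 6. Proof of Theorem A

Choose $\ell\neq p$ as in Theorem B, with $\mathfrak q\nmid\ell$. Fix an isomorphism $\bar{\mathbb Q}_\ell\cong\mathbb C$, extend scalars to this field, and write $\mathfrak h=\mathfrak h_\ell$. By (F1) it suffices to prove $\mathfrak h=\mathfrak g$.

**Lemma 6.1.** *The $W_\sigma$ are pairwise non-isomorphic as $\mathfrak h$-modules.*

*Proof.* An $\mathfrak h$-isomorphism gives $W_{\sigma'}\cong W_\sigma\otimes\chi$ for a character $\chi$ of $H_\ell$. By Lemma 2.1, for every embedding $K\to\bar{\mathbb Q}_\ell$ the set of Hodge–Tate weights of each $W_\sigma$ is exactly $\{0,1\}$. So all Hodge–Tate weights of $\chi\circ\rho_\ell$ vanish. By Tate's theorem and class field theory, $\chi\circ\rho_\ell$ has finite order. Since $H_\ell$ is connected, $\chi=1$, and therefore $\sigma=\sigma'$. ∎

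The polarization gives $W_\sigma^*\cong W_{\bar\sigma}$ as $\mathfrak h$-modules. By Lemma 6.1, $W_\sigma$ is not self-dual in type IV. It is symplectic in types I and II and orthogonal in type III [Mu]. Accordingly, let $\mathfrak l_\sigma$ be $\mathfrak{sl}(W_\sigma)$, $\mathfrak{sp}(W_\sigma)$ or $\mathfrak{so}(W_\sigma)$. Then
$$\mathfrak h\subset\mathfrak g\subset\prod_{\{\sigma,\bar\sigma\}}\mathfrak l_\sigma.\tag{4}$$

### The image on one constituent

Let $\mathfrak h_\sigma$ be the image of $\mathfrak h$ in $\mathfrak l_\sigma$. By Theorem B, $N_\ell$ has a nonzero component in every simple factor of $\mathfrak h$. If $N'$ and $N''$ are nonzero nilpotent operators, then $(N'\otimes1+1\otimes N'')^2\ne0$. Since $N_\ell^2=0$, it follows that $\mathfrak h_\sigma$ is simple.

By Sen's theorem, $H_\ell$ contains a Hodge–Tate cocharacter. It has two weights on $W_\sigma$, with multiplicities $n_\sigma^\pm$. The irreducible representations of simple Lie algebras that admit such a cocharacter are classified in [Se1, §3] and [Pi, Table 4.2]. Taking the type of self-duality into account, either $\mathfrak h_\sigma=\mathfrak l_\sigma$ or, up to duality, one of the following holds.

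- **(i)** $\mathfrak h_\sigma=\mathfrak{sl}_m$ acts on $\bigwedge^j$, with $m\ge5$ and $2\le j\le m/2$. The multiplicities are $\binom{m-1}{j-1}$ and $\binom{m-1}{j}$. The representation is self-dual exactly when $m=2j$. It is then symplectic for odd $j$ and orthogonal for even $j$.
- **(ii)** $\mathfrak h_\sigma$ is $\mathfrak{so}_{2s+1}$ or $\mathfrak{so}_{2s+2}$, acting on a spin or half-spin representation of dimension $2^s$, with $s\ge4$. The multiplicities are equal. The representation fails to be self-dual exactly for $\mathfrak{so}_{2s+2}$ with $s$ even. Otherwise it is symplectic for $s\equiv1,2\pmod4$ and orthogonal for $s\equiv0,3\pmod4$.
- **(iii)** $A$ has type III, $n=8$, and $\mathfrak h_\sigma=\mathfrak{so}_7$ acts on its spin representation.

We compute $r$ in cases (i) and (ii). Let $h\in\mathfrak h_\sigma$ be the semisimple element of an $\mathfrak{sl}_2$-triple containing the image of $N_\ell$. Its largest eigenvalue on $W_\sigma$ is $1$, with multiplicity $r$. On the standard representation, its eigenvalues are integers and are symmetric about $0$.

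In case (i), the $j$ largest of these integers are nonnegative and sum to $1$. So the eigenvalues are $(1,0,\dots,0,-1)$, and $r=\binom{m-2}{j-1}$.

In case (ii), write them as pairs $\pm h_i$ with $h_i\ge0$, with one further $0$ for $\mathfrak{so}_{2s+1}$. The largest eigenvalue on $W_\sigma$ is $\frac12\sum h_i$, or possibly $\frac12\sum h_i-\min h_i$ in the half-spin case. In that case there are at least five $h_i$, so $\min h_i\ge1$ would give an eigenvalue $\ge3/2$. Hence always $\sum h_i=2$. So $(h_i)$ is $(1,1,0,\dots)$ or $(2,0,\dots)$, and $r$ is $n/4$ or $n/2$.

In types I–III, case (i) or (ii) for a single $\sigma$ therefore makes $(A,v)$ exceptional.

In type IV we must also check the signature at every embedding. The characteristic polynomial of $\mathrm{Frob}_{\mathfrak q}$ over $E\otimes\mathbb Q_\ell$ has coefficients in $E$. So its sets of eigenvalues on the various $W_\sigma$ are Galois conjugate. By (F2), the rank of $\mathfrak h_\sigma$ is the rank of the group generated by the ratios of these eigenvalues. It is thus independent of $\sigma$.

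The rank and $n$ determine which of the non-self-dual possibilities occurs, including its parameters. Indeed, every prime power dividing $\binom mj$ is at most $m$, so the dimension in (i) is never a power of $2$. Hence the same case occurs for all $\sigma$, and again (i) or (ii) makes $(A,v)$ exceptional.

As $(A,v)$ is not exceptional, cases (i) and (ii) do not occur.

### All cases except type III with $n=8$

Now $\mathfrak h_\sigma=\mathfrak l_\sigma$ for all $\sigma$. Suppose the same simple factor of $\mathfrak h$ acts on $W_\sigma$ and $W_{\sigma'}$. Every automorphism of $\mathfrak l_\sigma$ sends the standard representation to itself or to its dual. So $W_{\sigma'}$ is isomorphic to $W_\sigma$ or $W_{\bar\sigma}$, and Lemma 6.1 gives $\sigma'\in\{\sigma,\bar\sigma\}$. Both inclusions in (4) are therefore equalities, which proves both assertions of the theorem.

### Type III with $n=8$

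Here triality intervenes, and we use three further results.

- MT holds if the adjoint Shimura datum has type $B_3$ or $D_4^{\mathbb R}$ [Va, Theorem 1.3.4].
- The conjugacy class of $\rho_\ell(\mathrm{Frob}_{\mathfrak q})$ in $G$ is defined over $\mathbb Q$ [KZ, Theorem 1.1].
- The Hodge–Tate cocharacter attached to $K\subset\mathbb C\cong\bar{\mathbb Q}_\ell$ is conjugate to $\mu$ in $G$. This follows from [Bl].

By Lemma 2.1, the image of $\mathfrak g$ in $\mathfrak{so}(W_\sigma)$ is a simple factor of $\mathfrak g$. It contains $\mathfrak h_\sigma$, so it has type $B_3$ or $D_4$. All factors have the same type, and Vasiu's theorem handles $B_3$. So assume that the type is $D_4$, and suppose $\mathfrak h\ne\mathfrak g$.

Each simple factor of $\mathfrak g$ has three irreducible representations of dimension $8$. On exactly one of them, which we call *special*, $\mu$ has three weights. The datum has type $D_4^{\mathbb R}$ precisely when the set of special representations is stable under $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$ [De, 2.3.8].

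Let $\mathcal U$ be the set of these $8$-dimensional representations $U$ for which $\mathrm{Frob}_{\mathfrak q}$ has the same characteristic polynomial on $\mathrm{End}(U)$ as on some $\mathrm{End}(W_\sigma)$. By [KZ], $\mathcal U$ is Galois-stable. By (F2), the condition is equivalent to $\mathrm{End}(U)\cong\mathrm{End}(W_\sigma)$ as $H_\ell$-modules. It forces $\mu$ to have weights in $\{-1,0,1\}$ on $\mathrm{End}(U)$. So $\mathcal U$ contains no special representation.

We claim that $\mathcal U$ contains two representations of one factor. If some $\mathfrak h_\sigma$ is $\mathfrak{so}_7$, then two of the three representations of $\mathfrak{so}(W_\sigma)$ restrict to its spin representation, and both lie in $\mathcal U$. Otherwise $\mathfrak h$ surjects onto every factor of $\mathfrak g$. Since $\mathfrak h\ne\mathfrak g$, one simple factor of $\mathfrak h$ then maps isomorphically to two distinct factors $\mathfrak{so}(W_\sigma)$ and $\mathfrak{so}(W_{\sigma'})$. Transporting $W_{\sigma'}$ to the first factor gives a member of $\mathcal U$, which differs from $W_\sigma$ by Lemma 6.1. This proves the claim.

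The Galois group permutes the factors transitively. So $\mathcal U$ consists of exactly the non-special representations, and the special ones form a Galois-stable set. The datum has type $D_4^{\mathbb R}$, and Vasiu's theorem gives $\mathfrak h=\mathfrak g$, a contradiction. This completes the proof of Theorem A. ∎
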